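\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the higher integrability of measures under differential and convex constraints and the vanishing mass problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Vector measures that solve a linear differential system $\cA\mu=\sigma$ and take values in a closed convex cone are studied. It is proved that all such measures belong locally to $L_q$ for some $q>1$ if and only if the cone meets the wave cone of $\cA$ only at the origin. The operator may have any order, its symbol need not have constant rank, and the cone need not be narrow. The method also gives a quantitative form of the vanishing mass conjecture for operators of any order.

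MSC classes: 35B65, 49J45, 42B37, 28B05
\end{abstract}

\section{Introduction}

This paper deals with the system
\begin{equation}\label{sys}
\cA\mu=\sum_{|\gamma|=k}A_\gamma D^\gamma\mu=\sigma,\qquad
\frac{d\mu}{d|\mu|}\in\cK\quad|\mu|\text{-a.e.},
\end{equation}
for a measure $\mu$ on a domain of $\R^d$ with values in a Euclidean space $V$. The $A_\gamma$ are constant matrices and $\cK\subset V$ is a closed convex cone. The operator $\cA$ is not elliptic in general. The amplitudes for which ellipticity fails form the wave cone
\[
\Lambda=\bigcup_{|\xi|=1}\ker\sum_{|\gamma|=k}A_\gamma\xi^\gamma .
\]
The question is whether the condition
\begin{equation}\label{cond}
\cK\cap\Lambda=\{0\}
\end{equation}
forces $\mu$ to have a density in $L_{q,loc}$ for some $q>1$.

In \cite{DR}, De Philippis and Rindler showed that the polar of the singular part of $\mu$ lies in $\Lambda$. Thus (\ref{cond}) implies that $\mu$ is absolutely continuous, but no estimate of the density results. In \cite{AR}, $L_q$-estimates were obtained for cones sufficiently close to a subspace on which $\cA$ is elliptic, and it was conjectured that this closeness is unnecessary. In \cite{GRS}, Guerra, Rai\c{t}\u{a} and Schrecker showed that the conjectured range of exponents is too large, because the range must depend on the cone. They proved estimates for particular cones and for operators such as the divergence and the curl. To our knowledge, it has remained open whether (\ref{cond}) always gives some gain of integrability. The classical positive cases rest on special structure: the maximum principle for the double divergence (\cite{Ba}, \cite{FS}), and the Monge--Amp\`ere equation for divergence-free positive tensors (\cite{Se}).

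We answer the question affirmatively for every $\cA$ and every $\cK$, and prove the corresponding scale invariant estimate on $\R^d$. We do not determine the best exponent $q$.

The method comes from the paper \cite{MP} of Mikulevi\v{c}ius and Pragarauskas, who derived an $L_p$-bound for the occupation measure of an arbitrary solution of a martingale problem. They combine two devices. First, the coefficient is frozen at a parameter, the frozen operator is estimated as a singular integral uniformly in the parameter, and only then is the parameter allowed to depend on the point. Second, the unknown measure is mollified, and a measurable coefficient is replaced by the quotient of the mollified flux and the mollified mass. By convexity, the quotient stays in the admissible class.

In \cite{MP} the freezing error is small because the principal coefficient is H\"older continuous. In (\ref{sys}) the role of the coefficient is played by the polar of $\mu$, which has no regularity. We therefore use both devices at all scales at once. The quotient is then a bounded martingale in the scale parameter, so the freezing errors are square summable over the scales. Their sum enters the $L_q$-norm with a factor $q-1$ and can be absorbed when $q$ is close to $1$.

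Some further ideas are borrowed. Freezing the polar is also the main step of \cite{DR}. The use of powers of harmonic extensions goes back to \cite{SW}. The passage from a square function bound to a reverse H\"older inequality is modelled on \cite{FKP} and \cite{Ka}. Our $V$ has finite dimension. For the infinite-dimensional convex class of all uniformly elliptic jump kernels, the related $L_p$ maximum principle is false (see \cite{JX}).

As an application, we treat Bouchitt\'e's vanishing mass conjecture (\cite{Bo}, see also \cite{BIR}), which describes the concentrations of $\cA$-free sequences. We recall that a proof for first order operators was recently announced by L. Gennaioli and F. Rindler. We have not been able to consult that work, and we claim no priority for the qualitative statement when $k=1$. Our version holds for every $k$ and comes with a rate.

The main theorems are formulated in Section 2. Section 3 contains the estimates of the frozen operator and of the freezing error, and the theorems are deduced from them in Section 4. Section 5 is devoted to equations with measurable coefficients and Section 6 to the vanishing mass problem.

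\section{Notation and main results}

Let $d\geq2$ and $k\geq1$. Let $V,W$ be finite-dimensional Euclidean spaces and $A_\gamma:V\to W$ linear maps. We write $B_R$ for the ball of radius $R$ centered at the origin, $|u|_p$ for the norm in $L_p(\R^d)$, and $|u|_{\beta,p}=|(1-\Delta)^{\beta/2}u|_p$ for the norm in $H^\beta_p(\R^d)$. The letter $C$ stands for constants that may change from line to line.

By a \emph{symbol} we mean a matrix function $m$ that is smooth on $\R^d\setminus\{0\}$ and positively homogeneous of degree zero. We put $T_mu=\mathcal F^{-1}(m\mathcal Fu)$, complexifying the spaces when needed. By the Mikhlin theorem (\cite{St}, Chapter IV), $T_m$ is bounded in $L_q$ for $1<q<\infty$. The symbol associated with $\cA$ is
\begin{equation}\label{symb}
a(\xi)=|\xi|^{-k}\sum_{|\gamma|=k}A_\gamma\xi^\gamma .
\end{equation}
So $|T_av|_q=|(-\Delta)^{-k/2}\cA v|_q$ is the homogeneous Sobolev norm of $\cA v$ of order $-k$. The set $\Lambda$ is a closed cone containing $0$.

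The Poisson kernel is $P_r(x)=c_d\,r(r^2+|x|^2)^{-(d+1)/2}$, and $u_r=P_r*u$. We use the same letter $u$ for the harmonic function $(x,r)\mapsto u_r(x)$ on $H=\R^d\times(0,\infty)$. On $H$, the operators $\nabla$ and $\Delta$ act in all $d+1$ variables, and $\iint$ means the integral over $H$ with respect to $dx\,dr$. Direct differentiation shows that
\begin{equation}\label{pk}
r|\nabla P_r|+r^2|\nabla^2P_r|\leq CP_r .
\end{equation}

\noindent\textbf{Assumption A.} The set $\cK\subset V$ is a closed convex cone and $\cK\cap\Lambda=\{0\}$.\medskip

The cone is allowed to contain lines. Our principal result is the following estimate.

\begin{theorem}\label{t1}
Let Assumption \textbf{A} hold. Then there is $q_0=q_0(\cA,\cK)\in(1,\frac d{d-1}]$ with the following property. For each $q\in(1,q_0)$ there is $N=N(\cA,\cK,q)$ such that
\begin{equation}\label{main}
|v|_q\leq N\big(|T_av|_q+|\dist(v,\cK)|_q\big),\qquad v\in L_q(\R^d,V).
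\end{equation}
\end{theorem}

Its local form answers the question of the Introduction.

\begin{theorem}\label{t2}
Let Assumption \textbf{A} hold and $q\in(1,q_0)$. Let $\mu$ be a finite $V$-valued measure on $B_2$ that satisfies (\ref{sys}) in $B_2$ with $\sigma\in H_q^{-k}(\R^d)$. Then $\mu$ has a density $v$ in $B_1$, and
\begin{equation}\label{loc}
|v|_{L_q(B_1)}\leq N\big(|\mu|(B_2)+|\sigma|_{-k,q}\big),\qquad N=N(\cA,\cK,q).
\end{equation}
Conversely, if a closed convex cone $\cK$ contains a nonzero element of $\Lambda$, then (\ref{sys}) has a singular solution with $\sigma=0$, and (\ref{main}) fails for all $q\in(1,\frac d{d-1})$.
\end{theorem}

\begin{remark}
\emph{Since $q<d/(d-1)$, any finite measure is an admissible $\sigma$. If $\sigma=0$, rescaling (\ref{loc}) gives the reverse H\"older inequality}
\[
\Big(R^{-d}\int_{B_R}|v|^qdx\Big)^{1/q}\leq NR^{-d}\int_{B_{2R}}|v|\,dx .
\]
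\end{remark}

\section{Auxiliary results}

In Subsections 3.1 and 3.2, $a$ is an arbitrary symbol acting on $V$. We fix a compact set $\cB\subset V$ such that
\begin{equation}\label{B}
a(\xi)e\neq0\quad\text{for all }e\in\cB,\ \xi\neq0 .
\end{equation}

\subsection{The frozen operator}

We begin with a kernel estimate.

\begin{lemma}\label{l1}
Let $\tau$ be smooth on $\R^d\setminus\{0\}$ and positively homogeneous of degree one, and let $K_r=\mathcal F^{-1}(\tau(\xi)e^{-r|\xi|})$. Then
\[
r|K_r(x)|\leq CP_r(x),\qquad\int K_r\,dx=0,
\]
where $C$ depends only on $d$ and on the $C^{d+2}$-norm of $\tau$ on the unit sphere.
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. Let $\sum_{j\in\mathbf Z}\varphi(2^{-j}\xi)=1$ be a smooth partition of unity with $\varphi$ supported in $\{1/2\leq|\xi|\leq2\}$. Substituting $\xi=2^j\eta$ and integrating by parts $d+2$ times, we get
\[
\big|\mathcal F^{-1}\big(\tau e^{-|\xi|}\varphi(2^{-j}\xi)\big)(x)\big|
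\leq C2^{j(d+1)}e^{-2^{j-2}}(1+2^j|x|)^{-d-2}.
\]
The sum over $j$ is bounded both by $C$ and by $C|x|^{-d-1}$, hence by $CP_1(x)$. So $K_1$ is integrable, and its Fourier transform vanishes at the origin.
\end{proof}

The next estimate is pointwise and uniform in the frozen vector $e$. We may therefore choose $e$ afterwards as a function of $(x,r)$.

\begin{lemma}\label{l2}
There is $C=C(d,a,\cB)$ with the following property. Let $1<q<\infty$, $v\in L_q(\R^d,V)$, $\rho\in L_q(\R^d)$ and $g=T_av$. Then for all $(x,r)\in H$, all $e\in\cB$ and all constant vectors $c$,
\[
r|(\nabla\rho)(x,2r)|\leq C\big(P_r*|v_r-e\rho_r|\big)(x)+C\big(P_r*|g_r-c|\big)(x).
\]
\end{lemma}

\begin{proof}
Consider the row vectors
\[
m_e(\xi)=\frac{(a(\xi)e)^*}{|a(\xi)e|^2},\qquad e\in\cB .
\]
By (\ref{B}) and compactness, these are symbols whose derivatives on the unit sphere are bounded uniformly in $e$. Since $m_e\,a\,e=1$,
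\[
\rho_r=T_{m_e}g_r-T_{m_ea}(v_r-e\rho_r).
\]
Each component of $(\nabla\rho)(\cdot,2r)$ is obtained from $\rho_r$ by applying the multiplier $\tau(\xi)e^{-r|\xi|}$, where $\tau=i\xi_j$ or $\tau=-|\xi|$. Hence it equals
\[
K_r^1*g_r-K_r^2*(v_r-e\rho_r),
\]
where $K^1_r$ and $K^2_r$ are the kernels of Lemma \ref{l1} for $\tau m_e$ and $\tau m_ea$. All these functions are continuous, so the equality holds at every $x$. As $K_r^1$ has zero integral, $g_r$ can be replaced by $g_r-c$. It remains to apply Lemma \ref{l1}.
\end{proof}

\subsection{Summation of the freezing errors}

For $1\leq p\leq2$, $\rho>0$ and $v\in V$, set
\[
\Psi_p(\rho,v)=\rho^p+\rho^{p-2}|v|^2 .
\]
It is essential that the constant in part (i) below does not blow up as $p\to1$.

\begin{lemma}\label{l3}
Let $\rho>0$, $v$ and $g$ be bounded random variables with means $\bar\rho,\bar v,\bar g$. Assume $|v|\leq\rho$, and put $e=\bar v/\bar\rho$.

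(i) If $1\leq p\leq2$, then
\[
(\E|v-e\rho|)^2\leq2\bar\rho^{\,2-p}\big[\E\Psi_p(\rho,v)-\Psi_p(\bar\rho,\bar v)\big].
\]

(ii) If $1<q<2$, then
\[
(\E|g-\bar g|)^2\leq\frac4{q-1}(\E|g|)^{2-q}\big[\E|g|^q-|\bar g|^q\big].
\]
\end{lemma}

\begin{proof}
(i) Put $b=v/\rho$, $X=\E\rho^p|b-e|^2$ and $J=\E\rho^p-\bar\rho^{\,p}$. By Jensen's inequality, $J\geq0$ and $\E\rho^{2-p}\leq\bar\rho^{\,2-p}$. So the Cauchy--Schwarz inequality gives
\[
(\E|v-e\rho|)^2=(\E\rho|b-e|)^2\leq\bar\rho^{\,2-p}X .
\]
Let $\kappa=\bar\rho^{\,p-1}$. Since $\E\rho(b-e)=0$,
\[
|\E\rho^p(b-e)|^2=|\E(\rho^p-\kappa\rho)(b-e)|^2
\leq X\,\E\big(\rho^p-2\kappa\rho+\kappa^2\rho^{2-p}\big)\leq XJ .
\]
Write $Y=\E\rho^p|b|^2-\bar\rho^{\,p}|e|^2$. From $|b-e|^2=|b|^2-|e|^2-2(e,b-e)$ we obtain
\[
X\leq Y-|e|^2J+2|e|(XJ)^{1/2}\leq Y+|e|^2J+X/2 .
\]
As $|e|\leq1$, it follows that $X\leq2(Y+J)$. The sum $Y+J$ is the expression in square brackets.

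(ii) The Hessian of $|y|^q$ is at least $q(q-1)|y|^{q-2}$ times the identity. On the segment joining $\bar g$ and $g$ we have $|y|\leq|g|+|\bar g|$. So Taylor's formula at $\bar g$ yields
\[
\E|g|^q-|\bar g|^q\geq\frac{q(q-1)}2\,\E\big[(|g|+|\bar g|)^{q-2}|g-\bar g|^2\big].
\]
Now apply the Cauchy--Schwarz inequality and the bound $\E(|g|+|\bar g|)^{2-q}\leq(2\E|g|)^{2-q}$.
\end{proof}

We now freeze $e$ at the quotient of the mollified field and the mollified mass.

\begin{proposition}\label{p1}
There is $C_0=C_0(d,a,\cB)\geq1$ with the following property. Let $1<q<2$ and $p\in\{1,q\}$. Let $\rho\in L_p\cap L_q$ be nonzero, $|v|\leq\rho$, $g=T_av$ and $G=|g|$. Define
\[
b(x,r)=\frac{v_r(x)}{\rho_r(x)},\qquad(x,r)\in H .
\]
Then there are Borel functions $Q_1,Q_2\geq0$ on $H$ such that
\begin{equation}\label{Q}
\iint\frac{Q_1}r\leq2|\rho|_p^p,\qquad\iint\frac{Q_2}r\leq|g|_q^q,
\end{equation}
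and at every point $(x,r)$ where $b\in\cB$,
\begin{equation}\label{key}
r^2|\nabla\rho|^2\leq C_0\Big(\rho_r^{2-p}Q_1+\frac1{q-1}G_r^{2-q}Q_2\Big).
\end{equation}
\end{proposition}

\begin{proof}
Set
\begin{align*}
Q_1(\cdot,2r)&=P_r*\Psi_p(\rho_r,v_r)-\Psi_p(\rho_{2r},v_{2r}),\\
Q_2(\cdot,2r)&=P_r*|g_r|^q-|g_{2r}|^q .
\end{align*}
Fix $(x,r)$. Regard $\rho_r(y)$, $v_r(y)$ and $g_r(y)$ as random variables with respect to the probability measure $P_r(x-y)dy$. They are bounded, and their means are $\rho_{2r}(x)$, $v_{2r}(x)$ and $g_{2r}(x)$. Also $\E|g_r|\leq G_{2r}(x)$. Lemma \ref{l3}(i) and Jensen's inequality show that $Q_1,Q_2\geq0$.

If $b(x,2r)\in\cB$, apply Lemma \ref{l2} with $e=b(x,2r)$ and $c=g_{2r}(x)$, and then Lemma \ref{l3}. This gives (\ref{key}) at the point $(x,2r)$.

Let $I(r)=\int\Psi_p(\rho_r,v_r)dx$. Then $0\leq I(r)\leq2|\rho|_p^p$ and
\[
\int Q_1(x,2r)\,dx=I(r)-I(2r).
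\]
The integral over the scales telescopes:
\[
\int_s^R[I(r)-I(2r)]\frac{dr}r=\int_s^{2s}I(r)\frac{dr}r-\int_R^{2R}I(r)\frac{dr}r\leq2|\rho|_p^p .
\]
Letting $s\to0$ and $R\to\infty$, we get the first bound in (\ref{Q}). The second follows in the same way with $I(r)=|g_r|_q^q$.
\end{proof}

\subsection{Green's formula and localization}

The facts in this subsection are standard. We include the short proofs.

\begin{lemma}\label{l4}
Let $p\geq1$ and $0\leq u\in L_p(\R^d)$. Let $\Phi\in C^2(H)$ satisfy
\[
|\Phi|+r|\nabla\Phi|+r^2|\nabla^2\Phi|\leq Cu_r^p,
\]
and put $I(r)=\int\Phi(x,r)dx$. Then there is a sequence $R_j\to\infty$ such that for each $s>0$,
\begin{equation}\label{green}
I(s)=\lim_{j\to\infty}\Big[I(R_j)+\int_s^{R_j}\!\!\int(r-s)\Delta\Phi\,dx\,dr\Big].
\end{equation}
In particular, for $q>1$ and every nonzero $u\geq0$ in $L_q(\R^d)$,
\begin{equation}\label{hs}
|u|_q^q=q(q-1)\iint r\,u_r^{q-2}|\nabla u|^2 .
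\end{equation}
\end{lemma}

\begin{proof}
We have $u_r\leq Cu_s$ for $s/2\leq r\leq2s$, so we may differentiate under the integral sign. The derivatives in $x$ integrate to zero, hence $I''(r)=\int\Delta\Phi\,dx$. Since $I$ is bounded, there are $R_j\to\infty$ with $R_jI'(R_j)\to0$. Taylor's formula at $R_j$ gives (\ref{green}).

By (\ref{pk}), this applies to $\Phi=u_r^q$, for which $\Delta\Phi=q(q-1)u_r^{q-2}|\nabla u|^2$. Here $I(R)\to0$ as $R\to\infty$ and $I(s)\to|u|_q^q$ as $s\to0$. So (\ref{hs}) follows by monotone convergence.
\end{proof}

\begin{lemma}\label{l5}
Let $a$ be given by (\ref{symb}) and $1<q<\frac d{d-1}$.

(i) For $v\in L_1\cap L_q$,
\[
|T_av|_q\leq C\big(|\cA v|_{-k,q}+|v|_1\big).
\]

(ii) Let $\phi\in C_0^\infty(B_2)$, and let $\mu$ be a finite measure with $\cA\mu=\sigma$ in $B_2$. Then
\[
|\cA(\phi\mu)|_{-k,q}\leq C\big(|\sigma|_{-k,q}+|\mu|(B_2)\big),\qquad C=C(\cA,q,\phi).
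\]
\end{lemma}

\begin{proof}
(i) Take $\chi\in C_0^\infty(\R^d)$ equal to $1$ near the origin, and split $a=\chi a+(1-\chi)a$. The first part contributes at most $C|\mathcal F^{-1}\chi*v|_q\leq C|v|_1$. The second contributes at most $C|\cA v|_{-k,q}$, because $(1-\chi)|\xi|^{-k}(1+|\xi|^2)^{k/2}$ is a Mikhlin multiplier.

(ii) Multiplication by $\phi$ is bounded in $H_q^{-k}$. By the Leibniz rule, $\cA(\phi\mu)-\phi\sigma$ is a sum of derivatives of order at most $k-1$ of measures with total variation at most $C|\mu|(B_2)$. Finite measures embed in $H_q^{-1}$, since the Bessel kernel of order one belongs to $L_q$ for $q<d/(d-1)$.
\end{proof}

\section{Proofs of the main theorems}

We first treat cones without lines. In this case the symbol may be arbitrary, and the general case will make use of this freedom.

\begin{lemma}\label{l6}
Let $\cK$ be a closed convex cone with $\cK\cap(-\cK)=\{0\}$. Let $a$ be a symbol such that $a(\xi)e\neq0$ for all $e\in\cK\setminus\{0\}$ and $\xi\neq0$. Then there are $q_1>1$ and $C$ such that
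\[
|v|_q\leq C|T_av|_q
\]
for all $q\in(1,q_1)$ and all $v\in L_q(\R^d,V)$ with values in $\cK$.
\end{lemma}

\begin{proof}
We may assume $v\neq0$. Since $\cK$ is closed, convex and contains no line, there is a linear functional $\ell$ with $\ell(e)\geq|e|$ on $\cK$. The set
\[
\cB=\{e\in\cK:\ell(e)=1\}
\]
is compact and satisfies (\ref{B}). Put $\rho=\ell(v)$, $g=T_av$ and $G=|g|$. Then $|v|\leq\rho$.

By convexity $v_r\in\cK$, and $\ell(v_r)=\rho_r>0$. Therefore $b=v_r/\rho_r$ belongs to $\cB$ at \emph{every} point of $H$. For $1<q<2$, Proposition \ref{p1} with $p=q$ gives
\begin{equation}\label{e1}
\iint r(\rho_r+G_r)^{q-2}|\nabla\rho|^2\leq C_0\Big(2|\rho|_q^q+\frac{|g|_q^q}{q-1}\Big).
\end{equation}
Applying (\ref{hs}) to $G$, when $G\neq0$, we also have
\begin{equation}\label{e2}
q(q-1)\iint r(\rho_r+G_r)^{q-2}|\nabla G|^2\leq|g|_q^q .
\end{equation}
This inequality is trivial when $G=0$. Now apply (\ref{hs}) to $\rho+G$, and use (\ref{e1}), (\ref{e2}) and $q<2$:
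\begin{align*}
|\rho|_q^q\leq|\rho+G|_q^q
&\leq2q(q-1)\iint r(\rho_r+G_r)^{q-2}\big(|\nabla\rho|^2+|\nabla G|^2\big)\\
&\leq8C_0(q-1)|\rho|_q^q+(4C_0+2)|g|_q^q .
\end{align*}
The constant $C_0$ does not depend on $q$, and $|\rho|_q$ is finite. With $q_1=1+(16C_0)^{-1}$ we conclude that
\[
|v|_q^q\leq|\rho|_q^q\leq(8C_0+4)|g|_q^q,\qquad1<q<q_1 .
\]
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Let $L=\cK\cap(-\cK)$, and let $\pi$ be the orthogonal projection of $V$ onto $L^\perp$. Since $\cK+L=\cK$, the set $\cK_0=\pi\cK=\cK\cap L^\perp$ is a closed convex cone without lines.

By Assumption \textbf{A}, the restriction $a_L(\xi)$ of the real matrix $a(\xi)$ to $L$ is injective for $\xi\neq0$. Hence
\[
S=(a_L^*a_L)^{-1}a_L^*,\qquad\Pi=\mathrm{Id}_W-a_LS
\]
are symbols (we put $S=0$ if $L=\{0\}$). Here $S(\xi)$ is a left inverse of $a_L(\xi)$, and $\Pi(\xi)$ is the orthogonal projection with kernel $a(\xi)L$.

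Suppose that $e\in\cK_0$ and $\Pi(\xi)a(\xi)e=0$. Then $a(\xi)(e-l)=0$ for some $l\in L$, so $e-l\in\cK\cap\Lambda=\{0\}$. Thus $e\in L\cap L^\perp=\{0\}$. Lemma \ref{l6} therefore applies to the cone $\cK_0$ and the symbol $\Pi a$. We put $q_0=q_1\wedge\frac d{d-1}$ and fix $q\in(1,q_0)$.

Assume first that $v\in L_q$ takes values in $\cK$. Since $\Pi a\pi=\Pi a$,
\[
|\pi v|_q\leq C|T_{\Pi a}\pi v|_q=C|T_\Pi T_av|_q\leq C|T_av|_q .
\]
Moreover $v-\pi v=T_S(T_av-T_a\pi v)$. It follows that $|v|_q\leq C|T_av|_q$.

For an arbitrary $v\in L_q$, let $v'(x)$ be the point of $\cK$ nearest to $v(x)$. Then $v'\in L_q$ and $|v-v'|=\dist(v,\cK)$. Hence
\[
|v'|_q\leq C|T_av'|_q\leq C|T_av|_q+C|\dist(v,\cK)|_q,
\]
and (\ref{main}) is proved.

\subsection{Proof of Theorem \ref{t2}}

Take $\phi\in C_0^\infty(B_2)$ with $0\leq\phi\leq1$ and $\phi=1$ on $B_1$. Let $\zeta_\varepsilon\geq0$ be a standard mollifier. The functions $v^\varepsilon=(\phi\mu)*\zeta_\varepsilon$ are smooth and compactly supported. They take values in $\cK$, because $\cK$ is a closed convex cone. By (\ref{main}) and Lemma \ref{l5},
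\[
|v^\varepsilon|_q\leq C\big(|\cA(\phi\mu)|_{-k,q}+|\mu|(B_2)\big)\leq C\big(|\sigma|_{-k,q}+|\mu|(B_2)\big).
\]
Since $v^\varepsilon\to\phi\mu$ in the sense of distributions, $\phi\mu$ has a density in $L_q$ with the same bound. This proves (\ref{loc}).

Conversely, let $0\neq e\in\cK$ and $a(\xi)e=0$ for a unit vector $\xi$. Let $\mu$ be $e$ times the surface measure on the hyperplane $\xi^\perp$. Then $\mu$ is singular and satisfies (\ref{sys}) with $\sigma=0$. The argument above used only (\ref{main}) and $1<q<d/(d-1)$, so (\ref{main}) cannot hold for any such $q$.

\section{Equations with measurable coefficients}

Theorem \ref{t2} applies to nonnegative solutions of adjoint equations of any order, for which no maximum principle is available. For scalar equations of the second order, estimates of this type are classical (\cite{Ba}, \cite{FS}).

\begin{corollary}\label{c1}
Let $\mathcal C$ be a compact convex set of families $c=(c_\gamma)_{|\gamma|=k}$, $c_\gamma\in W$, such that $\sum c_\gamma\xi^\gamma\neq0$ for all $c\in\mathcal C$ and $\xi\neq0$. Then there are $q>1$ and $N$, depending only on $d,k$ and $\mathcal C$, with the following property. Let $c:B_2\to\mathcal C$ be Borel, let $\sigma\in H_q^{-k}(\R^d)$, and let $\mu\geq0$ be a finite measure with
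\[
\sum_{|\gamma|=k}D^\gamma(c_\gamma\mu)=\sigma\quad\text{in }B_2 .
\]
Then $\mu$ has a density in $B_1$ whose $L_q$-norm is at most $N(\mu(B_2)+|\sigma|_{-k,q})$.
\end{corollary}

\begin{proof}
Let $V$ be the space of all families $(v_\gamma)_{|\gamma|=k}$ with $v_\gamma\in W$, and let $\cA v=\sum D^\gamma v_\gamma$. The set $\mathcal C$ is disjoint from the wave cone of $\cA$, and in particular $0\notin\mathcal C$. Hence $\cK=\{tc:t\geq0,\ c\in\mathcal C\}$ satisfies Assumption \textbf{A}. Apply Theorem \ref{t2} to the vector measure $c\mu$, whose variation is comparable with $\mu$.
\end{proof}

For even $k$ and $W=\R$, one can take for $\mathcal C$ all $c$ with $|c|\leq M$ and $\sum c_\gamma\xi^\gamma\geq\eta|\xi|^k$, where $M,\eta>0$ are arbitrary.

\section{Vanishing mass problem}

We now drop the pointwise constraint. Throughout this section $a$ is given by (\ref{symb}) and $1<q<d/(d-1)$. Let $S_V$ be the unit sphere of $V$, and let $\mathcal M$ be the set of probability measures on $S_V$ whose barycenter lies in $\Lambda$. The vanishing mass conjecture says that the directions in which an $\cA$-free sequence concentrates are distributed according to a mixture of elements of $\mathcal M$.

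\begin{proposition}\label{p2}
Let $v_j$ be bounded in $L_1(B_2,V)$, and let $\cA v_j=\sigma_j$ in $B_2$ with $\sigma_j$ bounded in $H_q^{-k}(\R^d)$. Assume that $v_j=y_j+w_j$, where the $y_j$ are uniformly integrable and $w_j\to0$ in measure. Let $\phi\in C_0^\infty(B_2)$, $0\leq\phi\leq1$. Suppose that for some $\theta>0$ and some probability measure $\nu$ on $S_V$,
\[
\int\phi\,|w_j|\,h\Big(\frac{w_j}{|w_j|}\Big)dx\to\theta\int h\,d\nu,\qquad h\in C(S_V).
\]
Then $\nu=\int_{\mathcal M}\nu'\,\varpi(d\nu')$ for some probability measure $\varpi$ on $\mathcal M$.
\end{proposition}

\subsection{Auxiliary results}

Denote by $\mathfrak F$ the class of convex, positively one-homogeneous functions $f$ on $V$ such that $|f(e)|\leq|e|$ on $V$ and $f\geq0$ on $\Lambda$. These functions are subadditive, hence Lipschitz with constant $1$. The quantitative form of the conjecture is the following inequality.

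\begin{theorem}\label{t3}
For each $\varepsilon\in(0,1)$ there is $N=N(\cA,q,\varepsilon)$ such that
\begin{equation}\label{vm}
\int f(v)\,dx\geq-\int(|v|\wedge\lambda)\,dx-\varepsilon-\frac N{\log\lambda}
\end{equation}
for all $f\in\mathfrak F$, all $\lambda\geq3$ and all $v\in L_1(\R^d,V)$ with $|v|_1+|\cA v|_{-k,q}\leq1$.
\end{theorem}

\begin{proof}
Both integrals in (\ref{vm}) are continuous on $L_1$. After mollifying, we may therefore assume that $v\in L_1\cap L_q$ and $v\neq0$. Put
\[
g=T_av,\qquad G=|g|,\qquad\rho=|v|+G1_{\{G>1\}},\qquad b=v_r/\rho_r .
\]
By Lemma \ref{l5}, $|g|_q^q+|\rho|_1\leq C_1$ with $C_1=C_1(\cA,q)\geq1$. Let $\delta=\varepsilon/(3C_1)$, and define
\[
\cB=\{e:|e|\leq1,\ \dist(e,\Lambda)\geq\delta\},\qquad
U=\{(x,r)\in H:\rho_r(x)\geq1,\ b(x,r)\in\cB\}.
\]

\emph{Two integral bounds.} On $U$ we have $G_r\leq\rho_r+1\leq2\rho_r$, and so $G_r^{2-q}\leq2\rho_r$. Proposition \ref{p1} with $p=1$ gives
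\begin{equation}\label{v1}
\iint1_U\,r\rho_r|\nabla\log\rho|^2\leq C(\cA,q,\varepsilon).
\end{equation}
Let $\Theta(e,s)$ be a function whose derivatives of order at most two are continuous and bounded on $\{|e|\leq1\}\times\R$. By (\ref{pk}), Lemma \ref{l4} applies with $p=1$ and $u=\rho$ to
\[
\Phi=\rho_r\,\Theta(b,\log\rho_r).
\]
Since $\rho$ and $\rho b$ are harmonic, the operator $\mathcal Lw=\rho^{-1}\Delta(\rho w)=\Delta w+2(\nabla\log\rho,\nabla w)$ satisfies $\mathcal Lb=0$ and $\mathcal L\log\rho=|\nabla\log\rho|^2$. The chain rule then gives
\begin{equation}\label{chain}
\frac{\Delta\Phi}{\rho}=\sum_{i=1}^{d+1}\Big[\Theta_{ee}(\partial_ib,\partial_ib)+2(\Theta_{es},\partial_ib)\,\partial_i\log\rho\Big]+(\Theta_{ss}+\Theta_s)|\nabla\log\rho|^2 .
\end{equation}
For $\Theta=|e|^2$ we have $0\leq\Phi\leq\rho$ and $\Delta\Phi=2\rho|\nabla b|^2$. So (\ref{green}) yields
\begin{equation}\label{v2}
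\iint r\rho_r|\nabla b|^2\leq C_1 .
\end{equation}

\emph{Choice of $\Theta$.} Let $F$ be the mollification of $f$ with an even nonnegative kernel supported in the ball of radius $\delta$. Then $F$ is convex, $|\nabla F|\leq1$ and $f\leq F\leq f+\delta$. Let $\beta$ be the same kind of mollification of $t\mapsto(t+2\delta)^-$ on the line. It is convex, and
\[
-1\leq\beta'\leq0,\qquad(t+2\delta)^-\leq\beta(t)\leq(t+\delta)^- .
\]
Take a smooth $\psi:\R\to[0,1]$ with $\psi(s)=1$ for $s\leq0$, $\psi(s)=0$ for $s\geq\log\lambda$, and $|\psi'|+|\psi''|\leq C/\log\lambda$. Put
\[
\Theta(e,s)=F(e)+\psi(s)\beta(F(e)).
\]
The function $t\mapsto t+\psi(s)\beta(t)$ is convex and nondecreasing, so $\Theta_{ee}\geq0$. For $|e|\leq1$, the derivatives $\Theta_s$, $\Theta_{ss}$ and $\Theta_{es}$ are bounded by $C/\log\lambda$. They vanish unless $s\geq0$ and $F(e)\leq-\delta$. In the latter case $f(e)\leq-\delta$. Since $f$ is $1$-Lipschitz and nonnegative on $\Lambda$, this forces $e\in\cB$. Thus, by (\ref{chain}),
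\[
\Delta\Phi\geq-\frac C{\log\lambda}\,\rho\,\big(|\nabla b|^2+1_U|\nabla\log\rho|^2\big).
\]

\emph{Conclusion.} Let $I(r)=\int\Phi(x,r)dx$. For large $R$ we have $\rho_R\leq1$ everywhere, and then $\Theta=F+\beta(F)\geq-2\delta$. Hence $I(R)\geq-2\delta C_1$. By (\ref{green}), (\ref{v1}) and (\ref{v2}),
\begin{equation}\label{v3}
I(r)\geq-2\delta C_1-\frac N{\log\lambda},\qquad r>0 .
\end{equation}
On the other hand, $\beta(F(b))\leq f(b)^-\leq|b|$. Also $\psi(\log\rho_r)=0$ unless $\rho_r\leq\lambda$, in which case $|v_r|\leq\lambda$. Therefore
\[
\Phi(\cdot,r)\leq f(v_r)+\delta\rho_r+|v_r|\wedge\lambda .
\]
Integrate in $x$, use (\ref{v3}), and let $r\to0$. Since $v_r\to v$ in $L_1$ and $3\delta C_1=\varepsilon$, we obtain (\ref{vm}).
\end{proof}

\subsection{Proof of Proposition \ref{p2}}

We first show that
\begin{equation}\label{lim}
\liminf_{j\to\infty}\int\phi f(w_j)\,dx\geq0,\qquad f\in\mathfrak F .
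\end{equation}
Given $\eta>0$, choose $M$ so that $z_j=y_j1_{\{|y_j|>M\}}$ satisfies $|z_j|_{L_1(B_2)}\leq\eta$ for all $j$. Put
\[
u_j=\phi(w_j+z_j)=\phi v_j-\phi(y_j-z_j).
\]
The last term is bounded by $M$. So by Lemma \ref{l5}(ii) there is $M'$ such that $|u_j|_1+|\cA u_j|_{-k,q}\leq M'$ for all $j$. Theorem \ref{t3}, applied to $u_j/M'$, gives
\[
\int\phi f(w_j)\,dx\geq-2\eta-\int_{B_2}(|w_j|\wedge M'\lambda)\,dx-M'\Big(\varepsilon+\frac N{\log\lambda}\Big).
\]
The integral on the right tends to zero, because $w_j\to0$ in measure. Letting in turn $j\to\infty$, $\lambda\to\infty$, $\varepsilon\to0$ and $\eta\to0$, we get (\ref{lim}).

The set $\mathcal M$ is weakly compact, so the mixtures of its elements form a weakly compact convex set. Suppose that $\nu$ does not belong to this set. By the Hahn--Banach theorem, after adding a constant and normalizing, there is $h\in C(S_V)$ with $|h|\leq1$ and
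\[
\int h\,d\nu<0\leq\int h\,d\nu',\qquad\nu'\in\mathcal M .
\]
Define
\[
f(e)=\inf\Big\{\int h\,d\omega:\ \omega\geq0\text{ a finite measure on }S_V,\ \int e'\,\omega(de')=e\Big\}.
\]
If $e\in\Lambda$, every nonzero competitor $\omega$ is a multiple of an element of $\mathcal M$. Hence $f\geq0$ on $\Lambda$.

For $e\neq0$, a point mass shows that $f(e)\leq|e|\,h(e/|e|)\leq|e|$. Adding to any competitor the mass $|e|$ at $-e/|e|$ produces a measure with first moment $0\in\Lambda$. This shows that $f(e)\geq-|e|$. The function $f$ is clearly subadditive and positively homogeneous, so $f\in\mathfrak F$. By (\ref{lim}),
\[
\theta\int h\,d\nu\geq\liminf_{j\to\infty}\int\phi f(w_j)\,dx\geq0 .
\]
This contradiction proves Proposition \ref{p2}.

\begin{thebibliography}{99}

\bibitem{AR} Arroyo-Rabasa, A., De Philippis, G., Hirsch, J., Rindler, F. and Skorobogatova, A., Higher integrability for measures satisfying a PDE constraint, \textit{Trans. Amer. Math. Soc.} 377 (2024), arXiv:2106.03077.

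\bibitem{BIR} Babadjian, J.-F., Iurlano, F. and Rindler, F., Shape optimization of light structures and the vanishing mass conjecture, \textit{Duke Math. J.} 172 (2023) 43--103.

\bibitem{Ba} Bauman, P., Positive solutions of elliptic equations in nondivergence form and their adjoints, \textit{Ark. Mat.} 22 (1984) 153--173.

\bibitem{Bo} Bouchitt\'e, G., Optimization of light structures: the vanishing mass conjecture, In: \textit{Homogenization 2001 (Naples)}, Gakk\=otosho, Tokyo, 2003, 131--145.

\bibitem{DR} De Philippis, G. and Rindler, F., On the structure of $\cA$-free measures and applications, \textit{Ann. of Math.} 184 (2016) 1017--1039.

\bibitem{FS} Fabes, E. B. and Stroock, D. W., The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations, \textit{Duke Math. J.} 51 (1984) 997--1016.

\bibitem{FKP} Fefferman, R. A., Kenig, C. E. and Pipher, J., The theory of weights and the Dirichlet problem for elliptic equations, \textit{Ann. of Math.} 134 (1991) 65--124.

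\bibitem{GRS} Guerra, A., Rai\c{t}\u{a}, B. and Schrecker, M., Compensation phenomena for concentration effects via nonlinear elliptic estimates, \textit{Ars Inveniendi Analytica} (2024), arXiv:2112.10657.

\bibitem{JX} Jiang, Y. and Xu, L., A counterexample to integral Aleksandrov--Bakelman--Pucci estimates for a nonlocal operator, arXiv:2610.16162, 2026.

\bibitem{Ka} Kazamaki, N., \textit{Continuous Exponential Martingales and BMO}, Lecture Notes in Mathematics 1579, Springer, 1994.

\bibitem{MP} Mikulevi\v{c}ius, R. and Pragarauskas, H., On the Cauchy problem for integro-differential operators in Sobolev classes and the martingale problem, \textit{J. Differential Equations} 256 (2014) 1581--1626.

\bibitem{Se} Serre, D., Divergence-free positive symmetric tensors and fluid dynamics, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018) 1209--1234.

\bibitem{St} Stein, E. M., \textit{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

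\bibitem{SW} Stein, E. M. and Weiss, G., On the theory of harmonic functions of several variables I, \textit{Acta Math.} 103 (1960) 25--62.

\end{thebibliography}
\end{document}
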